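\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\defn}[1]{{\bf #1}}
\newcommand{\step}[1]{\medskip\noindent\underline{\bf Step #1}:}

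\title{An inverse theorem for the spatial orchard problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We describe the finite subsets of real or complex projective space which
  have many collinear triples, up to what happens inside a single plane. The
  points are not assumed to lie on an algebraic surface. We prove that if $n$
  points have $n^2/K$ triple lines, then either $n^2/K^{O(1)}$ of these lines
  are coplanar, or the points can be represented by vectors in such a way that
  $n^2/K^{O(1)}$ of the collinearities are instances of the equation
  $x+y+z=0$.

  As a consequence, we obtain a theorem of Freiman type for sets in space which
  determine few directions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Summary of results}
Let $P\subseteq\PP^d(\CC)$ be finite, where $d\geq2$. A \defn{triple line} of
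$P$ is a line containing at least three of its points. Call a set $\cL$ of
triple lines \defn{planar} if its members lie in one plane. Call it
\defn{additive} if we can choose one non-zero vector $\hat p\in\CC^{d+1}$
representing each $p\in P$, so that every line of $\cL$ contains distinct
$a,b,c\in P$ with
\[\hat a+\hat b+\hat c=0.\]
Our main result says that these are the only two sources of many triple lines.

\begin{theorem}\label{t:main}
  There is an absolute constant $\kappa$ such that the following holds for all
  $d\geq 2$ and $K\geq2$. If $P\subseteq\PP^d(\CC)$ has $n$ points, then any
  set of at least $n^2/K$ triple lines of $P$ has a subset of size at least
  $n^2/K^\kappa$ which is planar or additive. If $P$ is real, then the plane
  or the vectors can be taken to be real.
\end{theorem}

There is no restriction relating $K$ to $n$. Applying the theorem repeatedly,
we see that for \emph{any} set of $n$ points, all but $n^2/K$ of the triple
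lines can be partitioned into at most $K^\kappa$ planar or additive families.

In the additive case, the Balog-Szemerédi-Gowers theorem \cite[\S2.5]{TV}
yields $n/K^{O(1)}$ points whose vectors form a set with doubling $K^{O(1)}$.
So for bounded $K$, by Freiman's theorem, a positive proportion of $P$ is the
projectivisation of a dense subset of a generalised arithmetic progression of
bounded rank.

We give two applications. The first says that, away from planes, a set can have
few directions only by having a large part with few differences.

\begin{corollary}\label{c:directions}
  Let $K\geq2$. If a set of $n\geq2$ points in $\CC^d$ determines at most $Kn$
  directions, then it has a subset $P'$ of size at least $n/K^{O(1)}$ which
  either is coplanar or satisfies $|P'-P'|\leq K^{O(1)}|P'|$.
\end{corollary}

The second recovers the main theorem of Bays, Dobrowolski and Zou \cite{BDZ},
now with polynomial bounds.

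\begin{corollary}\label{c:cubic}
  Let $K\geq 2$, and let $P$ be a set of $n$ points on a cubic surface in
  $\PP^3(\CC)$ which is not a union of three planes through a line. Then among
  any $n^2/K$ triple lines of $P$, at least $n^2/K^{O(1)}$ are coplanar.
\end{corollary}

\subsection{Background and motivation}
\subsubsection{Orchard problems}
Green and Tao \cite{GT} determined, for large $n$, the maximal number of lines
through exactly three of $n$ points in the real plane, and showed that the
extremal sets come from cubic curves. Elekes and Szabó \cite{ES-orchard} asked
what can be said when the number of triple lines is merely of order $n^2$. They
showed that cubics are again responsible if the points are known to lie on a
curve of bounded degree; see \cite{RSZ} for a quantitative form.

The corresponding problem in space is the subject of \cite{BDZ}. There the
points are assumed to lie on a cubic surface with smooth components. Unless the
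surface consists of three planes through a line, it is shown that $n^{2-\eta}$
triple lines force $n^{2-\eps}$ coplanar ones, for an inexplicit
$\eta=\eta(\eps)$. The final question of that paper concerns the size of $\eta$
and the case of a positive proportion of $n^2$.
Corollary~\ref{c:cubic} gives $\eta$ linear in $\eps$, and applies to
bounded $K$.

For arbitrary point sets in higher dimensions, the closest earlier results
bound the dimension. The robust Sylvester-Gallai theorem \cite{BDWY,DSW} places
$\Omega(n/K)$ of the points in a flat of dimension $O(K)$, and \cite{DG,Zahl}
find many points in a proper flat when there are too many lines with $R$
points, for large $R$. These results do not describe the configurations, and
they say nothing about triple lines in $\PP^3$.

\subsubsection{Higher-dimensional Elekes-Szabó}
Theorems of Elekes-Szabó type \cite{ES-groups,BaBr,BZ} find a group behind an
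algebraic relation in which any two points determine the third up to finitely
many choices. Collinearity on a surface is generically such a relation.
Collinearity in $\PP^3$ is not, and the group in Theorem~\ref{t:main} has
larger dimension than the ambient space.

For example, let $P$ be the set of rational points of $\PP^3$ of height at most
$H$, so that $n$ is of order $H^4$. The solutions of $x+y+z=0$ in primitive
integer vectors give $\Omega(n^2)$ triple lines, while a surface of bounded
degree contains only $O(n^{3/4})$ of the points. To recover the vector from the
point one has to clear denominators, which is not an algebraic operation. Our
task is to find this missing co-ordinate from the collinearities alone.

\subsection{Overview}
Suppose that we have about $n^2$ collinear triples in $A\times B\times C$. Two
triples $(a,b,c)$ and $(a',b',c)$ span a plane, so the lines $aa'$ and $bb'$
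meet at a point $z$. The Veblen-Young axiom for projective spaces asks that $z$
be again a point of the geometry. We show that an approximate form of this
axiom, namely that $z$ often lies in a set of about $n$ points, supplies the
missing co-ordinate.

To see why the approximate axiom should hold, suppose that $A$ and $B$ are well
spread in $\RR^3$, and cut each into $t^3$ cells. For fixed $c$, only $t^4$
pairs of cells are in line with $c$. So there are $n^3/t^4$ pairs of triples as
above in which $a,a'$ share a cell and $b,b'$ share a cell. They involve
$L=n^2/t^3$ lines $aa'$ and $bb'$, and $n^3/t^4$ exceeds $L^{3/2}$. The theorem
of Guth and Katz \cite{GK} then forces many of these lines to be concurrent.
We take $t=K^{O(1)}$ and apply that theorem in the dual space, where the
relevant multiplicities are $K^{O(1)}$; this is why no factor $\log n$ appears.

This count ignores the possibility that many pairs $a,a'$ span the same line.
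That possibility cancels the gain precisely when $A$ or $B$ has about $n^2/R^4$
lines with $R$ points, as a three-dimensional lattice does. So it cannot be
excluded, and it needs a separate argument. In a plane through such a rich line
$u$, the triples define a graph whose edges have only $R$ slopes. We show that
unless many vertices lie on a conic, this graph has a rigid part, which confines
$z$ to a short list of points of $u$ independent of the plane. Finally, we show
that there are not enough rich conics.

Several ingredients are borrowed. Pairs of triples with a common point form the
energy relation of \cite{BDZ}, and weak general position is adapted from
\cite{Hr,BDZ}. Gaining from nearby pairs is the proximity method of
\cite{So,SoZ}, and our cells are built by iterated partitioning in bounded
degree, as in \cite{SoT}. Raz and Solymosi \cite{RS} used intersecting lines in
space to find rigid parts of dense frameworks; we need in addition that the
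rigidity be witnessed by boundedly many edges. The exceptional role of conics
for bipartite frameworks goes back to \cite{BR}. The last step of the proof is
Elekes' theorem \cite{El} on rich lines in grids, which we take from
\cite{PRRW}.

\subsection{Outline of the paper}
\S\ref{s:prelims} collects the incidence bounds we use, sets up the
non-standard framework, and constructs the cells. \S\ref{s:quad} relates the
approximate Veblen-Young axiom to the choice of vectors. \S\ref{s:near} carries
out the count of nearby pairs, and \S\ref{s:lattice} treats the case it leaves
open. These rest respectively on Appendix~\ref{s:dual} and
Appendix~\ref{s:slopes}, which use nothing from the main text beyond
\S\ref{ss:facts}. In \S\ref{s:concl} we combine the two cases and deduce the
results stated above.

\section{Preliminaries}\label{s:prelims}
\subsection{Incidence bounds}\label{ss:facts}
We begin with the complex Szemerédi-Trotter theorem and its usual consequences.

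\begin{fact}[\cite{Toth}]\label{f:ST}
  $N$ points and $L$ lines in $\PP^2(\CC)$ have $O((NL)^{2/3}+N+L)$
  incidences. Hence, for $N$ points of which at most $M$ are collinear, and for
  $j\geq2$:
  \begin{enumerate}[(i)]
  \item $O(N^2/j^3+N/j)$ lines contain at least $j$ of the points;
  \item $O(N^2/j+NM)$ pairs of the points span such a line;
  \item if $M/N$ is below an absolute constant, the points span $\Omega(N^2)$
    lines.
  \end{enumerate}
\end{fact}

\begin{fact}\label{f:GK}
  Let $2\leq k\leq L^{1/2}$. Consider at most $L$ lines in $\PP^3(\CC)$, of
  which at most $kL^{1/2}$ lie in any plane or irreducible quadric. Then
  $O(L^{3/2}/k^2)$ points lie on at least $k$ of the lines.
\end{fact}

For $k=2$, this is due to Guth and Katz \cite{GK} over $\RR$ and to Kollár
\cite{Ko} over $\CC$. For $k\geq3$, it is the case $s=kL^{1/2}$ of the bound
$O(L^{3/2}/k^2+Ls/k^3+L/k)$ for families with at most $s$ lines in a plane.
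That bound is \cite[Theorem~4.5]{GK} over $\RR$, and was extended to $\CC$ by
Pham, Shen, Tran and Xue \cite[Theorem~1.4]{PSTX}.

\begin{remark}
  The recent preprint \cite{PSTX} is used only through Lemma~\ref{l:dual},
  which we apply to lines spanned by the given points. So the real case of
  Theorem~\ref{t:main} does not depend on it. Over $\CC$, Sheffer and Zahl
  \cite{ShZ} had already obtained Fact~\ref{f:GK} with an extra factor
  $O_\eta(L^\eta)$. With their result in its place, our proof gives the complex
  case whenever $K\geq n^\eta$ and $n\geq n_0(\eta)$, since the extra factor is
  then at most $K^3$.
\end{remark}

\begin{fact}[\cite{GK,BaBa}]\label{f:partition}
  \mbox{}
  \begin{enumerate}[(i)]
  \item Given $N$ points in $\RR^k$ and $D\geq1$, there is a non-zero
    polynomial $g$ of degree at most $D$ such that each connected component of
    $\{g\neq0\}$ contains $O_k(N/D^k)$ of the points.
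  \item If $Z\subseteq\RR^k$ is a variety of dimension at most $f$ defined in
    degree at most $D_0$, and $\deg g\leq D$, then $Z\cap\{g\neq0\}$ has
    $O_{k,D_0}(D^f)$ connected components.
  \end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorem~2.1]{PRRW}}]\label{f:affine}
  Let $G$ be a set of $N$ maps $y\mapsto\alpha y+\beta$ with $\alpha\neq0$, and
  suppose that at most $M$ of the points $(\alpha,\beta)\in\CC^2$ are collinear.
  Then $g_1^{-1}g_2=g_3^{-1}g_4$ has $O(M^{1/2}N^{5/2})$ solutions in $G$.
\end{fact}

\subsection{Non-standard setup}
\begin{definition}
  A \defn{triple system} of order $n$ is a set $T\subseteq A\times B\times C$
  of collinear triples, no two spanning the same line, where $A,B,C$ are
  disjoint sets of at most $n$ points each. We always take $A,B,C$ to be the
  co-ordinate projections of $T$. We call $T$ \defn{planar} if $A\cup B\cup C$
  lies in a plane, and \defn{additive} if the points have representing vectors
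  with $\hat a+\hat b+\hat c=0$ for all $(a,b,c)\in T$.
\end{definition}

Note that two points of a triple of $T$ determine the third.

From here until \S\ref{ss:finitary}, we work in an ultrapower with respect to a
non-principal ultrafilter on $\NN$, and keep the names $\RR$ and $\CC$ for the
ultrapowers of these fields. Sets of points, lines and triples, and functions
on them, are internal, so finitary results apply to them by transfer. Varieties
and semialgebraic sets are defined by finitely many polynomials of standard
degree; we refer to \cite{BCR} for their basic properties. The constants in
$O(\cdot)$ are standard.

Fix possibly non-standard $n$ and $K\geq2$. We write
\begin{align*}
  x\preceq y &\quad\text{if } x\leq K^my \text{ for some standard } m,\\
  x\prec y &\quad\text{if } K^mx<y \text{ for every standard } m.
\end{align*}
A set of points is \defn{large} if its size is $\succeq n$, and a set of
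triples is \defn{large} if its size is $\succeq n^2$. Otherwise they are
\defn{negligible}. An internal family of subsets of $A$ has a member of maximal
size, so if all its members are negligible then they are uniformly so. In
particular, a union of $\preceq1$ of them is negligible. We use this kind of
uniformity without comment.

\begin{assumption}\label{a:T}
  $T$ is a large triple system of order $n$ in $\PP^3(\CC)$, and no large subset
  of $T$ is planar.
\end{assumption}

This assumption passes to large subsets of $T$. It implies $1\prec n$, since a
single triple is planar. Our aim is to find a large additive subset. We fix an
affine chart $\CC^3=\RR^6$ containing all the points.

\subsection{Weak general position}
Let $p$ be a non-singular point of a real variety in $\CC^3$, with real tangent
space $\tau_p$. Call $p$ \defn{thick} if $\tau_p$ spans $\CC^3$ over $\CC$, and
\defn{thin} otherwise.

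\begin{definition}
  $T$ is in \defn{weak general position} (is \defn{wgp}) if every point of
  $A\cup B\cup C$ lies in $\succeq n$ triples, and each $S\in\{A,B,C\}$ is
  contained in an irreducible real variety $X_S$ such that:
  \begin{itemize}
  \item every proper subvariety of $X_S$ meets $S$ in a negligible set;
  \item the points of $S$ are non-singular on $X_S$, and are all thick or all
    thin.
  \end{itemize}
  We call $S$ thick or thin accordingly, and set $k_S:=\dim X_S\geq1$.
\end{definition}

\begin{lemma}\label{l:wgp}
  $T$ has a large wgp subset.
\end{lemma}
\begin{proof}
  Choose irreducible real varieties $X_A,X_B,X_C$ whose product contains a
  large subset $T'$ of $T$, with the sum of their dimensions minimal. By
  minimality, the triples of $T'$ having a co-ordinate in a given proper
  subvariety form a negligible set. So we may assume that no singular points
  occur and, by pigeonholing, that the points in each co-ordinate are all thick
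  or all thin. Now repeatedly delete any point lying in fewer than $|T'|/6n$ of
  the remaining triples, together with those triples. At least half of $T'$
  survives. A large set of surviving points meets a large set of triples, so by
  minimality it lies in no proper subvariety.
\end{proof}

For $p\in A\cup B\cup C$ and a plane $\pi$, let $j(p,\pi)$ be the number of
triples of $T$ which contain $p$ and lie in $\pi$. Let $M$ be the maximum of
these numbers. We will often \emph{project from $p$}: the triples containing
$p$ then become at most $n$ distinct points of $\PP^2$, and a plane $\pi\ni p$
becomes a line containing $j(p,\pi)$ of them.

\begin{lemma}\label{l:nondeg}
  \mbox{}
  \begin{enumerate}[(i)]
  \item No plane contains two of the sets $A,B,C$, and no line contains one of
    them.
  \end{enumerate}
  If $T$ is wgp, then moreover:
  \begin{enumerate}[(i)]\setcounter{enumi}{1}
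  \item A complex variety which does not contain $S\in\{A,B,C\}$ meets $S$ in a
    negligible set. A thick $S$ lies in no plane.
  \item $M\prec n$.
  \item No complex curve contains two of the sets $A,B,C$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (i) A plane containing two of the sets contains all three. Suppose that $A$
  lies on a line $\ell$. All triples but at most one lie in a unique plane
  $\pi\supseteq\ell$; let $T_\pi$ be the set of these in $\pi$. Then
  $|T_\pi|\leq|B\cap\pi\setminus\ell|\,|C\cap\pi\setminus\ell|$, so
  $\sum_\pi|T_\pi|^{1/2}\leq n$. Hence $|T|-1\leq n\max_\pi|T_\pi|^{1/2}$, and
  some $T_\pi$ is large, contrary to Assumption~\ref{a:T}.

  (ii) A complex variety either contains $X_S$ or meets it in a proper real
  subvariety. If a plane contains $X_S$, then $S$ is thin.

  (iii) If $j(p,\pi)\succeq n$, then $\pi$ contains large subsets of two of the
  sets, contradicting (i) and (ii).

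  (iv) Otherwise, by (ii), say $A$ and $B$ lie on irreducible curves $\Gamma_A$
  and $\Gamma_B$. By (i), neither is a line. For $c\in C$, consider the set of
  pairs of smooth points $(a,b)\in\Gamma_A\times\Gamma_B$ with $a,b,c$ distinct
  and collinear. It has $O(1)$ isolated points. Along any curve in it, both $a$
  and $b$ vary, and differentiating the relation $b-c=\rho(a-c)$ shows that the
  tangent lines at $a$ and $b$ are coplanar. So the tangent lines are coplanar
  for $|T|-O(n)$ pairs in $A\times B$. A proper subvariety of
  $\Gamma_A\times\Gamma_B$ contains only $O(n)$ such pairs, so every tangent of
  $\Gamma_A$ meets every tangent $\ell$ of $\Gamma_B$. Projection from $\ell$
  therefore has zero derivative on $\Gamma_A$, and $\Gamma_A$ lies in a plane
  through $\ell$. This plane is the span of $\Gamma_A$, so it contains every
  such $\ell$, and hence $\Gamma_B$. This contradicts (i).
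\end{proof}

\subsection{Cells}
Let $T$ be wgp and $S\in\{A,B,C\}$. Let $X_S^\circ$ be the semialgebraic set of
non-singular points of $X_S$ of the same type, thick or thin, as $S$. Define an
integer $e_S$, and a proper complex affine subspace $H_p\ni p$ for each
$p\in X_S^\circ$, by
\[
  (e_S,H_p):=\begin{cases}
    (0,\ p+\tau_p+i\tau_p) & \text{if $S$ is thin,}\\
    (1,\ p+(\tau_p\cap i\tau_p)) & \text{if $S$ is thick and $k_S<6$,}\\
    (2,\ \{p\}) & \text{if $k_S=6$.}
  \end{cases}
\]
A thick set has $k_S\geq3$, so in all cases $k_S\geq3e_S$.

\begin{lemma}\label{l:dim}
  \mbox{}
  \begin{enumerate}[(i)]
  \item For any complex line $\ell$, the set
    $\{p\in X_S^\circ\cap\ell:\ell\not\subseteq H_p\}$ has real dimension at
    most $e_S$.
  \item If $k_S=3e_S$, then any complex curve meets $X_S^\circ$ in real
    dimension at most $e_S$.
  \end{enumerate}
\end{lemma}
\begin{proof}
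  A complex line through $p$ which is not contained in $H_p$ meets $p+\tau_p$
  in real dimension at most $e_S$. This bounds the tangent spaces of any
  manifold contained in the set in (i). Part (ii) is trivial if $k_S=6$. If
  $k_S=3$ and $S$ is thick, then no $\tau_p$ contains a complex line, so
  $X_S^\circ$ contains no open piece of a complex curve.
\end{proof}

\begin{lemma}\label{l:cells}
  Fix a standard $\eps>0$ and a standard bound on the complexity of the
  semialgebraic sets $Z$ below. There is a standard $t_0$ such that whenever
  $t_0\leq t\preceq1$, each $S\in\{A,B,C\}$ can be partitioned into a
  negligible set and sets called \defn{cells}, so that:
  \begin{enumerate}[(i)]
  \item each cell of $S$ has at most $nt^{-k_S+\eps}$ points;
  \item any $Z\subseteq\RR^6$ of dimension at most $f$ meets at most
    $t^{f+\eps}$ cells of $S$;
  \item any $Z\subseteq\RR^6\times\RR^6$ of dimension at most $f$ meets at most
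    $t^{f+\eps}$ products of a cell of $A$ with a cell of $B$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Choose a linear map $\phi_S:\RR^6\to\RR^{k_S}$ which is injective on $S$ and
  has Zariski dense image on $X_S$. Let $D$ be a large standard integer, and
  let $D^h\leq t<D^{h+1}$. Apply Fact~\ref{f:partition}(i) to $\phi_S(S)$, and
  set aside the points at which the polynomial vanishes. Repeat this with the
  points in each component, to depth $h$. The cells are the sets obtained at
  the last level. We have used $t^{O(1)}\preceq1$ polynomials, each defining a
  proper subvariety of $X_S$, so the points set aside form a negligible set.

  In what follows, $\gamma$ is a standard constant independent of $D$. Each
  cell has at most $n(\gamma D^{-k_S})^h$ points. In (iii), $Z$ lies in a
  variety of bounded complexity and dimension at most $f$. Take two nodes at
  the same level of the constructions for $A$ and $B$, with polynomials $g$ and
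  $g'$. By Fact~\ref{f:partition}(ii) applied to
  $g(\phi_A(x))g'(\phi_B(y))$, the set $Z$ meets at most $\gamma D^f$ products
  of their children. So $Z$ meets at most $(\gamma D^f)^h$ products of cells.
  The same bound holds in (ii). It now suffices to have
  $\gamma\leq D^{\eps/2}$ and $D^6\leq t_0^{\eps/2}$.
\end{proof}

\section{Quadrilaterals}\label{s:quad}
Fix an arbitrary vector $\mathbf p$ representing each point $p$. Each triple
$(a,b,c)\in T$ satisfies a relation
$\lambda\mathbf a+\mu\mathbf b+\nu\mathbf c=0$ with non-zero coefficients,
unique up to scale. To make $T$ additive is to make the ratios of these
coefficients equal to $1$ by rescaling the vectors. We consider one ratio at a
time.

\begin{definition}
  The pair $\{A,C\}$ \defn{splits} if there are functions $g:A\to\CC^\times$
  and $h:C\to\CC^\times$ such that $\lambda/\nu=g(a)/h(c)$ on a large subset of
  $T$. Splitting of $\{A,B\}$ and of $\{B,C\}$ is defined in the same way.
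\end{definition}

Most of the paper is devoted to the following statement, whose proof is
completed in \S\ref{s:concl}.

\begin{proposition}\label{p:two}
  If $T$ is wgp, then at least two of the three pairs split.
\end{proposition}

\begin{definition}
  A \defn{quadrilateral} with apex in $C$ is an ordered pair of distinct
  triples $(a,b,c),(a',b',c)\in T$. Its \defn{sides} are the lines $u=aa'$ and
  $v=bb'$. They are distinct, and span the \defn{plane} of the quadrilateral.
  Its \defn{Veblen point} is $z=u\cap v$.
\end{definition}

The apex is in $C$ unless we say otherwise. A quadrilateral is determined by
$(a,a',c)$. Also $z\notin\{a,b\}$, since the two triples span different lines.

\begin{lemma}\label{l:veblen}
  Suppose that $(a,a',z)$ takes $\preceq n^2$ values on some set of
  $\succeq n^3$ quadrilaterals. Then $\{A,C\}$ splits.
\end{lemma}
\begin{proof}
  Write $\theta(a,c)$ for the ratio $\lambda/\nu$ of the triple containing $a$
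  and $c$. In a quadrilateral, the non-zero vector
  $\theta(a,c)\mathbf a-\theta(a',c)\mathbf a'$ lies in the span of $\mathbf b$
  and $\mathbf b'$, so it represents $z$. Hence $(a,a',z)$ determines
  $\theta(a,c)/\theta(a',c)$. By Cauchy-Schwarz, there are $\succeq n^4$ tuples
  $(a,a',c,c')$ with
  \[\theta(a,c)/\theta(a',c)=\theta(a,c')/\theta(a',c').\]
  Fix $(a',c')$ occurring in $\succeq n^2$ of them. Set $g(a):=\theta(a,c')$
  and $h(c):=\theta(a',c')/\theta(a',c)$ where these are defined, and give $g$
  and $h$ the value $1$ elsewhere.
\end{proof}

We also need to know that the plane of a typical quadrilateral contains few
points.

\begin{lemma}\label{l:poor}
  Let $T$ be wgp and $2\leq s\preceq1$. There are $O(n^3/s)$ quadrilaterals
  whose plane contains more than $s^6$ points of $A\cup B$.
\end{lemma}
\begin{proof}
  Fix $c$ and project from it. The triples containing $c$ give a set $Y$ of at
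  most $n$ points, and $A\cup B$ gives a weighted set of total weight at most
  $2n$. We must count the pairs in $Y$ spanning a line of weight more than
  $s^6$. By Fact~\ref{f:ST}(ii) and $M\prec n$, the lines with at least $s$
  points of $Y$ account for $O(n^2/s)$ pairs.

  Any other line accounts for at most $s^2$ pairs. If its weight exceeds $s^6$,
  then it contains a point of weight more than $s^3$, or more than $s^3$
  weighted points. There are at most $2n/s^3$ points of weight more than $s^3$,
  each on at most $n$ lines spanned by $Y$. By Fact~\ref{f:ST}(i), there are
  $O(n^2/s^3)$ lines of the second kind. So these lines too account for
  $O(n^2/s)$ pairs.
\end{proof}

\section{Nearby triples}\label{s:near}
In this section and the next, $T$ is wgp.

\begin{definition}\label{d:lattice}
  $S\in\{A,B,C\}$ is \defn{lattice-like} if $k_S=3e_S$ and, for every standard
  $\eta>0$, there is an integer $R$ with $K^{1/\eta}\leq R\preceq1$ such that
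  at least $n^2/R^{4+\eta}$ lines each contain at least $R$ points of $S$.
\end{definition}

\begin{proposition}\label{p:near}
  Either both $\{A,C\}$ and $\{B,C\}$ split, or one of $A$ and $B$ is
  lattice-like.
\end{proposition}
\begin{proof}
  Suppose that the two pairs do not both split. Fix a small standard $\eps>0$,
  and let $t$ be a standard power of $K$. We take $t$ so large that $t^\eps$
  exceeds $K$, $n^2/|T|$, $\log t$, and the standard constants occurring below,
  none of which depends on $t$. In this proof, $x\lesssim y$ means
  $x\leq t^{O(\eps)}y$ with an absolute implied constant. Take cells as in
  Lemma~\ref{l:cells}, and set
  \[f:=\min(k_A+e_B,\ k_B+e_A)\leq8.\]

  \step1 We find $\gtrsim n^3/t^f$ quadrilaterals in which $a,a'$ share a cell
  and $b,b'$ share a cell.

  Discard the triples in which $a$ or $b$ is in no cell, and those with
  $c\in H_a\cup H_b$. They form a negligible set. Indeed, by
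  Lemma~\ref{l:nondeg}, $H_a\cap C$ is negligible unless $C$ spans a plane and
  $H_a$ is that plane, and such a plane meets $A$ in a negligible set. The same
  applies to $H_b$.

  For $c\in C$, let $Z_c$ be the set of $(a,b)\in X_A^\circ\times X_B^\circ$
  such that $a,b,c$ are collinear and $c\notin H_a\cup H_b$. By
  Lemma~\ref{l:dim}(i), its fibres over $X_A^\circ$ have dimension at most
  $e_B$, and its fibres over $X_B^\circ$ have dimension at most $e_A$. So
  $\dim Z_c\leq f$.

  Divide the remaining triples into \emph{classes} according to $c$, the cell
  of $a$, and the cell of $b$. By Lemma~\ref{l:cells}(iii), there are at most
  $nt^{f+\eps}$ classes. So at least $|T|/2$ triples lie in classes of size at
  least $|T|/(4nt^{f+\eps})\succeq n$. Since $M\prec n$, projecting from $c$
  and applying Fact~\ref{f:ST}(iii) shows that the pairs from such a class, of
  size $N$ say, span $\Omega(N^2)$ planes. Select exactly one quadrilateral for
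  each such class and each plane it spans. This gives $\gtrsim n^3/t^f$
  quadrilaterals.

  Discard those whose plane contains more than $t^{54}$ points of $A\cup B$. By
  Lemma~\ref{l:poor}, there are $O(n^3/t^9)$ of these. If $A$ is thick, also
  discard those with $a'\in H_a$, and if $B$ is thick, those with $b'\in H_b$.
  By Lemma~\ref{l:nondeg}(ii), there are $\prec n^3$ of these. We are left with
  a set $\cQ_0$ of $\gtrsim n^3/t^f$ quadrilaterals.

  \step2 We count their sides.

  For a side $u$, call $a\in u$ \emph{marked} if it belongs to the first triple
  $(a,b,c)$ of a member of $\cQ_0$ with $aa'=u$. Let $R_u$ be the number of
  marked points on $u$, and define $R_v$ for the sides $v=bb'$ in the same way.
  A pair $(u,v)$ occurs for at most $R_uR_v$ members of $\cQ_0$. Indeed, it
  determines the plane, while $(a,b)$ determines the class.

  There are $\lesssim n^2/t^{k_A}$ ordered pairs of distinct points of $A$
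  sharing a cell. If a cell contains $j\geq1$ marked points of $u$, then it
  provides at least $\max(j,j^2/2)$ such pairs on $u$. Furthermore, the marked
  points of $u$ lie in $\lesssim t^{e'_A}$ cells, where
  \[e'_A:=e_A \text{ if $A$ is thick},\qquad e'_A:=k_A-1\text{ if $A$ is thin}.\]
  This follows from Lemma~\ref{l:cells}(ii): in the thick case we use
  Lemma~\ref{l:dim}(i), and in the thin case we use that $u\cap X_A$ is a proper
  subvariety of $X_A$. Using Cauchy-Schwarz for the second inequality, we get
  \begin{equation}\label{e:moments}
    \sum_uR_u\lesssim n^2t^{-k_A},\qquad \sum_uR_u^2\lesssim n^2t^{e'_A-k_A}.
  \end{equation}
  The corresponding bounds hold for $B$.

  Since $R_u,R_v\leq t^{54}$, there are powers of two $R_A,R_B$ and a set
  $\cQ\subseteq\cQ_0$ with $|\cQ|\gtrsim n^3/t^f$ on which
  $R_A\leq R_u<2R_A$ and $R_B\leq R_v<2R_B$. Let $U$ and $V$ be the sets of
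  sides $u$ and $v$ of members of $\cQ$. Each side contains $\preceq1$ points
  of $A\cup B$, so belongs to $\preceq n$ quadrilaterals. Hence
  $n^2\preceq|U|,|V|\leq n^2$. By symmetry, we may assume $|V|\leq|U|$.

  \step3 We apply the Guth-Katz bound.

  The plane of a member of $\cQ$ contains at most $m:=t^{108}$ lines of
  $U\cup V$. So Lemma~\ref{l:dual} gives a set $\cW$ of $\preceq n$ points and
  smooth quadrics such that, for all but $\lesssim R_AR_B|U||V|^{1/2}$ members
  of $\cQ$, either the Veblen point is in $\cW$ or both sides lie on a quadric
  in $\cW$.

  A smooth quadric $W$ contains two lines through each of its points. So it
  contains both sides of $\preceq|A\cap W||B\cap W|$ members of $\cQ$. By
  Lemma~\ref{l:nondeg}(ii) and (iv), this is $\prec n^2$ for all but at most one
  $W$. So the quadrics in $\cW$ account for $\prec n^3$ members of $\cQ$.

  Now consider the members with $z\in\cW$. The pair $(a,z)$ takes $\preceq n^2$
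  values and determines $u$, leaving $\preceq1$ choices for $a'$. The same holds
  for $(b,z)$ and $b'$. If there were $\succeq n^3$ such members, then both
  pairs would split by Lemma~\ref{l:veblen}. So there are $\prec n^3$, and we
  conclude from \eqref{e:moments} that
  \[n^3t^{-k_A-e_B}\lesssim|\cQ|\lesssim R_AR_B|U||V|^{1/2}
    \lesssim n^2t^{-k_A}\bigl(|V|R_B^2\bigr)^{1/2}.\]
  Together with \eqref{e:moments} for $B$, this gives
  \begin{equation}\label{e:tight}
    n^2t^{-2e_B}\lesssim|V|R_B^2\lesssim n^2t^{e'_B-k_B}.
  \end{equation}
  The exponents are integers and $\eps$ is small, so $k_B\leq2e_B+e'_B$. This is
  false if $B$ is thin. So $B$ is thick and $k_B=3e_B$.

  Now $|V|R_B\lesssim n^2t^{-3e_B}$ by \eqref{e:moments}. So \eqref{e:tight}
  yields first $R_B\gtrsim t^{e_B}$, and then $|V|R_B^4\gtrsim n^2$. In
  particular, $K^{1/(2\eps)}\leq t^{1/2}\leq R_B\preceq1$ and
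  $|V|\geq n^2/R_B^{4+O(\eps)}$.

  Thus for every small $\eps$, one of $A$ and $B$ satisfies the condition of
  Definition~\ref{d:lattice} with $\eta=O(\eps)$. One of them does so for
  arbitrarily small $\eps$, and is lattice-like.
\end{proof}

\section{The lattice-like case}\label{s:lattice}
\begin{proposition}\label{p:lattice}
  If $A$ is lattice-like and $k_C=3e_C$, then both $\{A,B\}$ and $\{A,C\}$
  split.
\end{proposition}
\begin{proof}
  Fix a small standard $\eps>0$. Take $R$ as in Definition~\ref{d:lattice},
  with $\eta\leq\eps$ so small that every point lies in at least $n/R^\eps$
  triples and $R^\eps$ exceeds the standard constants occurring below. In this
  proof, $x\lesssim y$ means $x\leq R^{O(\eps)}y$ with an absolute implied
  constant. Choose a set $U$ of exactly $\lceil n^2/R^{4+\eps}\rceil$ lines,
  with $R$ points of $A$ marked on each.

  \step1 We construct many graphs with few slopes.

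  For $u\in U$ and a plane $\pi\supseteq u$, let $G_{u,\pi}$ be the bipartite
  graph on $(B\cup C)\cap\pi\setminus u$ in which $b$ and $c$ are adjacent if
  $(a,b,c)\in T$ for some $a$ marked on $u$. Together, these graphs have at most
  $2n|U|$ vertices, and their total number of edges is at least
  \[\tfrac12n|U|R^{1-\eps}\geq\tfrac12n^3/R^{3+2\eps}.\]

  Let $J_0:=R^{3/2+2\eps}$. We bound the number of edges with
  $j(a,\pi)\geq J_0$. Fix $a$, marked on $D_a\leq n$ lines, and project from
  $a$. These lines become $D_a$ points. The planes with
  $j\leq j(a,\pi)<2j$ become $\Lambda_j=O(n^2/j^3+n/j)$ lines. By
  Fact~\ref{f:ST}, they account for
  $O\bigl(j((D_a\Lambda_j)^{2/3}+D_a+\Lambda_j)\bigr)$ edges, which is
  \[O\bigl(D_a^{2/3}n^{4/3}/j+n^2/j^2+n^{4/3}j^{1/3}+nj\bigr).\]
  Sum this over dyadic $j$ between $J_0$ and $M$. The last two terms contribute
  $\prec n^2$. Then sum over $a$. Since $\sum_aD_a=R|U|\leq n^2/R^3$, we have
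  $\sum_aD_a^{2/3}\leq n^{5/3}/R^2$, so the total is
  \[O\bigl(n^3/(R^2J_0)+n^3/J_0^2\bigr)=O(n^3/R^{3+4\eps}).\]

  Delete these edges, and then repeatedly delete vertices of degree less than
  $R^{1-2\eps}$. The second operation removes at most $2n|U|R^{1-2\eps}$ edges,
  so $\gtrsim n^3/R^3$ edges survive. Each graph now has at most $RJ_0$ edges,
  and hence at most $2RJ_0/R^{1-2\eps}\leq R^{3/2+5\eps}$ vertices. The number
  of non-empty graphs is $\gtrsim n^3/R^{11/2}$. Lemma~\ref{l:slopes} applies
  to each of them, with $5\eps$ in place of $\eps$ and with $\Sigma$ the set of
  marked points of $u$. Write $\cE_u\subseteq u$ for the set it provides; this
  has size $\preceq1$ and does not depend on $\pi$.

  \step2 Suppose that at least half of the non-empty graphs satisfy
  conclusion (i) of Lemma~\ref{l:slopes}.

  Each such graph contains a path $b,c,b'$ for which the line $bb'$ meets $u$ in
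  $\cE_u$. This is a quadrilateral with side $u$, plane $\pi$, and Veblen point
  in $\cE_u$. We obtain $\succeq n^3$ distinct quadrilaterals, on which
  $(a,a',z)$ takes at most $\sum_uR^2|\cE_u|\preceq n^2$ values. So $\{A,C\}$
  splits by Lemma~\ref{l:veblen}. Using paths $c,b,c'$ and quadrilaterals with
  apex in $B$, we find that $\{A,B\}$ splits as well.

  \step3 Suppose instead, for a contradiction, that
  $\gtrsim n^3/R^{11/2}$ of the graphs satisfy conclusion (ii).

  In each of them, choose a set $C_{u,\pi}\subseteq C$ of
  $m:=\lceil R^{1-15\eps}\rceil$ vertices lying on a smooth conic. There are
  $\gtrsim n^3/R^{9/2}$ tuples $(u,\pi,c)$ with $c\in C_{u,\pi}$.

  Fix $c$ and $\pi$, and let $j=j(c,\pi)$. Exactly $j$ points of $A\cap\pi$ lie
  in a triple with $c$, and any $u$ with $c\in C_{u,\pi}$ contains at least
  $R^{1-2\eps}$ of them. So by Fact~\ref{f:ST}(i),
  \begin{equation}\label{e:mult}
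    |\{u:c\in C_{u,\pi}\}|\lesssim j^2/R^3+j/R.
  \end{equation}
  Projecting from $c$ and summing over dyadic $j$ between $R^2$ and $M$, we see
  that the number of tuples with $j(c,\pi)\geq R^2$ is
  \[\lesssim n\sum_j\Bigl(\frac{n^2}{j^3}+\frac nj\Bigr)\frac{j^2}{R^3}
    \lesssim\frac{n^3}{R^5}.\]
  Discard these tuples. For the others, the bound in \eqref{e:mult} is
  $\lesssim R$.

  Now apply Lemma~\ref{l:cells} with $t:=R^{(1-20\eps)/e_C}$. Since $k_C=3e_C$,
  each cell of $C$ has $\lesssim n/R^3$ points. By Lemma~\ref{l:dim}(ii), each
  conic meets at most $R^{1-19\eps}\leq m/8$ cells. Discard also the
  $\prec n^3$ tuples in which $c$ is in no cell.

  We have discarded less than a quarter of the tuples, so at least half of the
  sets $C_{u,\pi}$ retain $m/2$ points. Each of these sets contains at least
  $m/2-2m/8=m/4$ three-element sets of retained points lying in a single cell.
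  Three points on a smooth conic determine $\pi$, after which there are
  $\lesssim R$ choices for $u$. So the number of three-element subsets of cells
  of $C$ is
  \[\gtrsim\frac{n^3}{R^{11/2}}\cdot\frac mR\gtrsim\frac{n^3}{R^{11/2}}.\]
  But this number is $\lesssim n(n/R^3)^2=n^3/R^6$. For small $\eps$, this is a
  contradiction.
\end{proof}

\section{Elekes-Szabó for collinearity in space}\label{s:concl}
\begin{proof}[Proof of Proposition~\ref{p:two}]
  Suppose that at most one pair splits. By Proposition~\ref{p:near} and
  symmetry, among any two of $A,B,C$ there is a lattice-like set. So two of them
  are lattice-like, say $A$ and $C$. But then two pairs split by
  Proposition~\ref{p:lattice}.
\end{proof}

\begin{theorem}\label{t:ns}
  Under Assumption~\ref{a:T}, $T$ has a large additive subset.
\end{theorem}
\begin{proof}
  By Lemma~\ref{l:wgp} and Proposition~\ref{p:two}, we may pass to a large
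  subset on the whole of which one splitting identity holds. Applying the same
  two results to this subset, we may assume that a second, different, splitting
  identity holds too. Shrinking once more, we may assume that $T$ is wgp. The
  two pairs have a set in common, say $A$, so
  \[\mu/\lambda=h_1(b)/g_1(a),\qquad\nu/\lambda=h_2(c)/g_2(a)\]
  on $T$. Set $\hat a:=g_1(a)\mathbf a$, $\hat b:=h_1(b)\mathbf b$,
  $\hat c:=h_2(c)\mathbf c$, and $F:=g_1/g_2$. Then
  \[\hat a+\hat b+F(a)\hat c=0\quad\text{for all }(a,b,c)\in T.\]
  It suffices to show that $F$ is constant on a large subset of $A$. Indeed,
  such a subset meets a large set of triples, and the constant can be absorbed
  into $\hat c$.

  Let $\psi:\CC^4\to\CC$ be a linear form which is injective on the chosen
  vectors. Taking it generic, we may also assume that if three of the points
  $(F(a),\psi(\hat a))\in\CC^2$ lie on a non-vertical line, then the
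  corresponding points $(F(a),\hat a)\in\CC^5$ are collinear. Consider the
  distinct affine maps $\sigma_a(y):=F(a)y+\psi(\hat a)$, and let
  $Y:=\{\psi(\hat c):c\in C\}$. If $(a,b,c),(a',b,c')\in T$, then
  $\sigma_a^{-1}\sigma_{a'}$ sends $\psi(\hat c')$ to $\psi(\hat c)$.

  By Cauchy-Schwarz, there are $\succeq n^2$ pairs $(a,a')$ for which this
  happens for $\succeq n$ points $b$. For these pairs, the graph of
  $\sigma_a^{-1}\sigma_{a'}$ is a line containing $\succeq n$ points of
  $Y\times Y$. By Fact~\ref{f:ST}(i), there are $\preceq n$ such lines. By
  Cauchy-Schwarz again, the equation
  $\sigma_{a_1}^{-1}\sigma_{a_2}=\sigma_{a_3}^{-1}\sigma_{a_4}$ has
  $\succeq n^3$ solutions. So by Fact~\ref{f:affine}, some line contains
  $(F(a),\psi(\hat a))$ for a large set of $a$. If this line were not vertical,
  then these points $a$ would be collinear, contradicting
  Lemma~\ref{l:nondeg}(i) and (ii). So $F$ is constant on this set.
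\end{proof}

\subsection{Finitary consequences}\label{ss:finitary}
We now return to the standard fields and to finite sets.

\begin{theorem}\label{t:finite}
  There is an absolute constant $\kappa$ such that for $K\geq2$, any triple
  system $T$ of order $n$ in $\PP^d(\CC)$ with $|T|\geq n^2/K$ has a planar or
  additive subset of size at least $n^2/K^\kappa$.
\end{theorem}
\begin{proof}
  We may assume $d=3$. Indeed, a generic linear map $\CC^{d+1}\to\CC^4$ is
  injective on the span of any four of the points. So it takes $T$ to a triple
  system, and both coplanarity and relations $\hat a+\hat b+\hat c=0$ pull
  back.

  If the theorem fails, take a counterexample for each $\kappa\in\NN$. Their
  ultraproduct is a large triple system with no large planar or additive
  subset, contradicting Theorem~\ref{t:ns}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
  Choose three points of $P$ on each of the given lines. Under a random
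  partition of $P$ into three parts, they fall in different parts with
  probability $2/9$. So we obtain a triple system of order $n$ and size at least
  $n^2/K^4$, to which Theorem~\ref{t:finite} applies.

  Suppose that $P$ is real. Coplanar real lines lie in a real plane. In the
  additive case, we can replace each $\hat p$ by
  $\operatorname{Re}(\zeta\hat p)$ for a single generic $\zeta\in\CC$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:directions}]
  By Fact~\ref{f:ST}(iii), applied after a generic projection, either
  $\Omega(n)$ of the points are collinear and we are done, or they span
  $\Omega(n^2)$ lines. Dividing the points at random into two parts, we then get
  a triple system of order $Kn$ and size $\Omega(n^2)$, in which $C$ consists of
  points at infinity. Let $T'$ be the subset given by Theorem~\ref{t:finite}. If
  it is planar, then its plane contains at least $|T'|^{1/2}$ of the given
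  points.

  Otherwise, write $\hat a=g(a)(1,a)$ and $\hat b=-h(b)(1,b)$. On $T'$ we have
  $g(a)=h(b)$ and $\hat c=g(a)(0,b-a)$. Let $T'_s$ be the part of $T'$ on which
  $g(a)=h(b)=s$. Then $\sum_s|T'_s|^{1/2}\leq n$, so some $T'_s$ has size at
  least $(|T'|/n)^2\geq n^2/K^{O(1)}$. On this part, $b-a$ is determined by $c$,
  and so takes at most $Kn$ values. We conclude by the Balog-Szemerédi-Gowers
  theorem and Ruzsa's triangle inequality \cite[Chapter~2]{TV}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cubic}]
  Otherwise, passing to triple systems and taking an ultraproduct as above, we
  obtain $T$ satisfying Assumption~\ref{a:T} on a cubic surface which is not a
  union of three planes through a line. By Theorem~\ref{t:ns}, we may assume
  that $T$ is additive. Let $\hat A,\hat B,\hat C$ be the sets of vectors.
  Arguing as in Lemma~\ref{l:wgp}, we may assume that each point lies in
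  $\succeq n$ triples, and that these sets lie on irreducible complex
  subvarieties $Y_A,Y_B,Y_C$ of the affine cone over the surface and meet their
  proper subvarieties in negligible sets.

  For $b\in B$, the map $x\mapsto-\hat b-x$ takes a large subset of $\hat A$ to
  a large subset of $\hat C$, so $Y_C=-\hat b-Y_A$. The same holds for the other
  permutations. Hence the three varieties have the same stabiliser under
  translation, a linear subspace $V$, and each of $\hat A,\hat B,\hat C$ lies in
  one coset of $V$. So $Y_A,Y_B,Y_C$ are cosets of $V$, and their linear spans
  are contained in the cone. By Lemma~\ref{l:nondeg}(i), these spans define
  three distinct planes in the surface. Then $\dim V=2$, and the three planes
  share the line $\PP(V)$, a contradiction.
\end{proof}

Our argument gives no explicit value of $\kappa$. It also says nothing about
the planar alternative, since two lines in a plane always meet.

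\begin{question}
  What is the best value of $\kappa$? If $n$ points in $\PP^2(\CC)$ have
  $n^2/K$ triple lines, must $n^2/K^{O(1)}$ of these lines either form an
  additive set, or each contain three of the points lying on one fixed cubic
  curve?
\end{question}

\appendix
\section{Coplanar pairs of lines}\label{s:dual}
Here we put Fact~\ref{f:GK} in the dual and bipartite form used in
\S\ref{s:near}.

\begin{lemma}\label{l:dual}
  Let $U$ and $V$ be finite sets of lines in $\PP^3(\CC)$ with $|V|\leq|U|$,
  and let $2\leq m\leq|V|^{1/2}$. Consider the pairs $(u,v)\in U\times V$ of
  distinct lines which span a plane containing at most $m$ lines of $U\cup V$.
  There is a set $\cW$ of $O(|U||V|^{-1/2}\log m)$ points and smooth quadrics
  such that all but $O(|U||V|^{1/2}\log m)$ of these pairs meet at a point in
  $\cW$ or lie together on a quadric in $\cW$.
\end{lemma}
\begin{proof}
  Dividing $U$ into at most $2|U|/|V|$ parts of size at most $|V|$, it suffices
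  to treat one part $U'$, with the bounds $O(L^{1/2}\log m)$ and
  $O(L^{3/2}\log m)$, where $L:=2|V|$. Let $\cL$ be the set of lines dual to
  those of $U'\cup V$. Each of our pairs becomes a pair meeting at a point which
  lies on at most $m$ lines of $\cL$. Fix a power of two $k\in[2,m]$, and
  consider the pairs for which this number of lines is in $[k,2k)$.

  As long as some plane or irreducible quadric contains more than $kL^{1/2}$ of
  the remaining lines of $\cL$, record it and delete those lines. We record at
  most $L^{1/2}/k$ surfaces. No deleted line passes through a point outside
  these surfaces, so by Fact~\ref{f:GK}, $O(L^{3/2})$ pairs meet at such points.
  A line has at most $2L^{1/2}/k$ intersections with recorded surfaces not
  containing it, and these intersections account for
  $O(L\cdot(L^{1/2}/k)\cdot k)=O(L^{3/2})$ pairs.

  In every other pair, both lines lie on one recorded surface. This surface is
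  not a quadric cone, since two lines of a cone meet only at its vertex, which
  lies on more than $kL^{1/2}\geq2k$ lines of $\cL$. Dualising back, the lines
  of a plane become the lines through a point, and the lines of a smooth quadric
  become the lines of a smooth quadric. We conclude by summing over $k$.
\end{proof}

\section{Graphs with few slopes}\label{s:slopes}
In this appendix we prove the rigidity statement used in \S\ref{s:lattice}. The
essential point is that the set $\cE$ depends on neither the plane nor the
graph.

\begin{lemma}\label{l:slopes}
  Let $0<\eps\leq\frac1{100}$, and let $R$ be sufficiently large in terms of
  $\eps$. For any set $\Sigma$ of $R$ points on a line $u\subseteq\PP^3(\CC)$,
  there is a set $\cE\subseteq u$ of size $R^{O_\eps(1)}$ with the following
  property.

  Let $\pi\supseteq u$ be a plane, and let $G$ be a non-empty bipartite graph
  whose vertices are distinct points of $\pi\setminus u$. Suppose that its edges
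  span distinct lines, each meeting $u$ in $\Sigma$. Suppose also that $G$ has
  minimum degree at least $\Delta:=R^{1-\eps}$ and has at most
  $J:=R^{3/2+\eps}$ vertices. Then one of the following holds:
  \begin{enumerate}[(i)]
  \item each part of $G$ contains two vertices which have a common neighbour
    and span a line meeting $u$ in $\cE$;
  \item some smooth conic contains at least $R^{1-3\eps}$ vertices of each part.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Fix a co-ordinate on $u$ in which $\Sigma\subseteq\CC$. Identify
  $\pi\setminus u$ with $\CC^2$ so that the lines of slope $s$ meet $u$ at $s$.
  These lines are the level sets of $\phi_s(\xi_1,\xi_2):=\xi_2-s\xi_1$. For an
  integer $h=h(\eps)$ to be chosen, let $\cE$ consist of:
  \begin{itemize}
  \item the points $[Q_0(\bar s):Q_1(\bar s)]$, where $\bar s\in\Sigma^h$ and
    $Q_0,Q_1$ are integer polynomials with degrees and coefficients bounded by
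    $h$, not both vanishing at $\bar s$;
  \item the fixed points of those non-identity projective transformations of
    $u$ which send three points of $\Sigma$ into $\Sigma$.
  \end{itemize}
  Then $|\cE|\leq O_h(R^h)+2R^6$.

  \step1 We find a subgraph of high average degree which is generated by three
  vertices in boundedly many steps.

  For a set $X$ of vertices, let $X^+$ be $X$ together with all vertices having
  at least two neighbours in $X$. Suppose that $X$ lies in one part and
  $1\leq|X|\leq\Delta/2$. We claim that for some vertex $y$, the set
  $(X\cup\{y\})^+$ contains at least
  \[\min\bigl(\Delta/2,\ |X|\Delta^2/4J\bigr)\]
  vertices of the other part. Let $N(X)$ be the neighbourhood of $X$. If
  $|N(X)|\leq|X|\Delta/2$, then at least $|X|\Delta/2$ edges go from $X$ to
  $X^+$, and so they reach at least $\Delta/2$ vertices. Otherwise, at least
  $|X|\Delta^2/4$ edges go from $N(X)$ to vertices outside $X$, and we take for
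  $y$ a vertex receiving the most. This proves the claim.

  Apply the claim to a single vertex, and then to
  $\lceil\Delta^2/4J\rceil$ of the resulting vertices. We obtain a set $X_0$ of
  at most three vertices such that, with $X_{i+1}:=X_i^+$,
  \[|X_2|\geq R^{1-6\eps}/16\geq2J/\Delta.\]
  At most $J$ edges go from $X_i$ to vertices outside $X_{i+1}$. So for
  $i\geq2$, the set $X_{i+1}$ spans at least
  $(|X_i|\Delta-J)/2\geq|X_i|\Delta/4$ edges. For some $2\leq i\leq2+2/\eps$ we
  have $|X_{i+1}|\leq R^\eps|X_i|$. Set $X:=X_{i+1}$ and $N:=|X|$. Then $X$
  spans at least $NR^{1-2\eps}/4$ edges.

  \step2 We redraw this subgraph with the same slopes.

  Write $p_x\in\CC^2$ for the position of $x\in X$. Let $\cD$ be the vector
  space of maps $q:X\to\CC^2$ such that $\phi_s(q_x)=\phi_s(q_y)$ whenever $xy$
  is an edge of slope $s$ in $X$. Then $p\in\cD$. Call a pair of distinct
  $x,y\in X$ \emph{rigid} if $q_x-q_y$ is a multiple of $p_x-p_y$ for all
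  $q\in\cD$.

  Two edges at a vertex have different slopes. So by the construction of $X$,
  each $q_x$ is a linear function of the at most six co-ordinates of
  $q|_{X_0}$, whose coefficients are obtained from elements of $\Sigma$ by
  $O_\eps(1)$ field operations. In these co-ordinates, $\cD$ is cut out by at
  most six of the edge equations. By Cramer's rule, $\cD$ therefore has a basis
  obtained from $\Sigma$ by $O_\eps(1)$ field operations. If $x,y$ is a rigid
  pair, then $q_x-q_y$ is a non-zero multiple of $p_x-p_y$ for some $q$ in this
  basis. So for a suitable $h(\eps)$, the line spanned by any rigid pair meets
  $u$ in $\cE$.

  Now fix $q\in\cD$ such that $q_x-q_y$ is a multiple of $p_x-p_y$ only for
  rigid pairs. This just requires avoiding finitely many proper subspaces.

  \step3 We compare the two drawings.

  For $x\in X$, consider the line
  \[\ell_x:=\{(s,\phi_s(p_x),\phi_s(q_x)):s\in\CC\}\subseteq\CC^3.\]
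  These $N$ lines are distinct. If $xy$ is an edge, then $\ell_x$ meets
  $\ell_y$, and the first two co-ordinates of the intersection point describe
  the line spanned by the edge. So distinct edges give distinct points.

  As long as some plane or irreducible quadric contains more than $2N^{1/2}$ of
  the remaining lines, remove those lines as one group. There are at most
  $N^{1/2}$ groups. By Fact~\ref{f:GK} with $k=2$, there are $O(N^{3/2})$ edges
  between lines which are never removed. If one end of an edge is removed
  strictly before the other, or is the only end removed, then the edge gives an
  intersection of one of the surfaces with a line not contained in it. There are
  $O(N^{3/2})$ of these too. Since $N^{1/2}\leq R^{3/4+\eps}$, at least half of
  the edges in $X$ lie within groups. So some group contains a connected
  subgraph $G'$ of minimum degree at least
  $R^{1-2\eps}/8\geq R^{1-3\eps}=:\delta$. Let $W\subseteq\PP^3$ be the surface
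  of this group. It is not a quadric cone, since the lines of $G'$ have more
  than one intersection point.

  Suppose that $W$ is a plane, say
  $\alpha_1\xi_1+\alpha_2\xi_2+\alpha_3\xi_3=\alpha_0$. Then
  $\alpha_2p_x+\alpha_3q_x=(\alpha_1,\alpha_0)$ for all $x\in G'$. The $p_x$ are
  distinct, so $\alpha_3\neq0$. By the choice of $q$, all pairs in $G'$ are
  rigid, and (i) holds.

  So suppose that $W$ is a smooth quadric. Since $G'$ is connected, its two
  parts lie in the two rulings. Let $o$ be the point at infinity on the third
  axis. Projection from $o$ takes $\ell_x$ to the line
  $\{(s,\phi_s(p_x)):s\in\CC\}$, which is dual to the point $p_x$. If
  $o\notin W$, then the planes spanned by $o$ and the lines of $W$ are the
  tangent planes of $W$ through $o$, and these form a smooth conic. Hence the
  points $p_x$, $x\in G'$, lie on a smooth conic, and (ii) holds.

  Finally, suppose $o\in W$. All the lines of one ruling meet the line of the
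  other ruling through $o$, so their projections are concurrent. Thus each part
  of $G'$ lies on a line in $\pi$. Consider either part, on the line $v$ say,
  and let $y_1$ be a vertex of the other part. Since $\delta(\delta-1)>2J$, some
  $y_2\neq y_1$ has three common neighbours with $y_1$ in $G'$. Neither $y_i$
  lies on $v$, as edges span distinct lines. The projections
  $\rho_1,\rho_2:v\to u$ from $y_1$ and $y_2$ are distinct isomorphisms. Both
  fix $u\cap v$, and both send the three common neighbours into $\Sigma$. So
  $\rho_2\rho_1^{-1}$ witnesses that $u\cap v\in\cE$, and (i) holds.
\end{proof}

\end{document}
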